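# Additive Spanners Resilient to Multiple Vertex Failures

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $G$ be an undirected unweighted graph on $n$ vertices. A subgraph $H$ is an *$f$ vertex fault tolerant ($f$-VFT) spanner with additive stretch $\beta$* if, after any $f$ vertices fail, every distance in $H$ exceeds the corresponding distance in $G$ by at most $\beta$. Without failures, constant stretch is possible with $O(n^{4/3})$ edges, and this exponent is optimal. The same exponent is known for edge failures. For vertex failures, the best published exponents are $3/2$ for one failure and $7/4$ for two [Gupta and Khan, ICALP17], and they tend to $2$ as $f$ grows.

We show that the optimal exponent is $4/3$ for vertex failures as well. For every fixed $f$, we construct in polynomial time an $f$-VFT spanner with constant additive stretch and $\tilde O(n^{4/3})$ edges. For arbitrary $f$, we prove that stretch $O(f\log^4 n)$ is possible with $O(n^{4/3}\log n+fn)$ edges. This stretch is optimal up to polylogarithmic factors for all $f\le n^{1/3-\varepsilon}$. The second result comes from a general reduction, which also makes near-additive, sublinear additive and linear-size spanners resilient to vertex failures.

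## 1 Introduction

A fault tolerant subgraph is a sparse part of a network that continues to serve its purpose after a few components fail. When the purpose is routing, the subgraph must retain short paths. Retaining exact shortest paths is expensive. The fault tolerant BFS structures of Parter and Peleg [18], Parter [17], and Gupta and Khan [12] do so from $\sigma$ sources, and for $f$ failures such a structure needs $\Omega(\sigma^{1/(f+1)}n^{2-1/(f+1)})$ edges [17]. It is therefore natural to allow a small additive error, and in return to ask for all sources at once.

**Definition 1** ($f$-VFT spanner). *A subgraph $H$ of $G=(V,E)$ is an $f$-VFT spanner with additive stretch $\beta$ if, for every $F\subseteq V$ with $|F|\le f$ and all $s,t\notin F$,*
$$\mathrm{dist}_{H\setminus F}(s,t)\le \mathrm{dist}_{G\setminus F}(s,t)+\beta .$$

For $f=0$, stretch $6$ is possible with $O(n^{4/3})$ edges [3]. Abboud and Bodwin [1] proved that $O(n^{4/3-\varepsilon})$ edges do not suffice even for stretch $n^{o(1)}$. For $f$ *edge* failures, stretch $O(f)$ is possible with $O(fn^{4/3})$ edges [8, 5].

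Vertex failures have proved harder. For a single failure, Parter [16] and Bilò et al. [5] obtained constant stretch with $\tilde O(n^{3/2})$ edges.[^1] For several failures, the known constructions go through exact multiple source BFS structures. Gupta and Khan [12] obtained $O(n^{7/4})$ edges for two failures in this way, and Bodwin et al. [6] obtained $\tilde O(fn^{2-1/(2^f+1)})$ edges for $f$ failures. By the lower bound above, this route cannot give an exponent bounded away from $2$ for all $f$. To our knowledge, no such exponent was known for any additive stretch depending only on $f$.

The difficulty has a simple source. After $f$ edge failures, a shortest path splits into $f+1$ shortest paths of the original graph [2]. Nothing of this kind holds after even one vertex failure. If the failed vertex was adjacent to everything, then the original distances say almost nothing about the new ones.

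[^1]: $\tilde O(\cdot)$ hides factors polylogarithmic in $n$. In statements for fixed $f$, their exponents may depend on $f$.

### 1.1 Our Contributions

We determine the optimal exponent for every fixed number of vertex failures.

**Theorem 2** (Constant stretch). *For every fixed $f$ there is a constant $\beta_f=2^{O(f^2)}$ such that every $n$-vertex graph has an $f$-VFT spanner with additive stretch $\beta_f$ and $O(n^{4/3}\log^{f+3}n)$ edges. It can be computed in polynomial time.*

If polylogarithmic factors are allowed in the stretch, then the dependence on $f$ becomes linear, and up to $n^{1/3}$ failures cost only a logarithmic factor in size.

**Theorem 3** (Any number of failures). *For every $f\ge1$, every $n$-vertex graph has an $f$-VFT spanner with additive stretch $O(f\log^4 n)$ and $O(n^{4/3}\log n+fn)$ edges. It also has one with additive stretch $O(f\log^3 n)$ and $O(n^{4/3}(\log n+f^{2/3}))$ edges.*

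| Vertex failures | Additive stretch | Edges | Reference |
|---|---|---|---|
| $1$ | $4$ | $\tilde O(n^{3/2})$ | [5] |
| $2$ | $2$ | $O(n^{7/4})$ | [12] |
| $f$ | $2$ | $\tilde O(fn^{2-1/(2^f+1)})$ | [6] |
| any fixed $f$ | constant | $\tilde O(n^{4/3})$ | Theorem 2 |
| any $f$ | $O(f\log^4n)$ | $O(n^{4/3}\log n+fn)$ | Theorem 3 |

The exponent $4/3$ is optimal for stretch $n^{o(1)}$ by [1]. The term $fn$ is necessary because a spanner of the complete graph must have minimum degree greater than $f$ when $f\le n-2$. Section 7 shows that for $f\le n^{1/3-\varepsilon}$, stretch below $f/\log n-2$ forces $\Omega(n^{4/3+2\varepsilon})$ edges.

The method behind Theorem 3 applies to any tradeoff between size and error.

**Theorem 4** (General reduction). *Let $e:[0,\infty)\to[0,\infty)$ be concave and nondecreasing. Suppose that every graph with at most $n$ vertices has a subgraph with at most $S$ edges in which each distance $d$ becomes at most $d+e(d)$. Then for every $f\ge 1$ there is $M=O(f\log^4n)$ such that every $n$-vertex graph $G$ has a subgraph $H$ with $O((S+n)\log n+fn)$ edges and the following property. Whenever $|F|\le f$ and $d=\mathrm{dist}_{G\setminus F}(s,t)$ is finite,*
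$$\mathrm{dist}_{H\setminus F}(s,t)\le d+M\,e(d/M)+O(M\log n).$$

Theorems 3 and 4 are existence results. We do not claim polynomial time constructions for them.

### 1.2 Related Work

Multiplicative VFT spanners are well understood [7], and we use them to cross individual edges. Fault tolerant spanners with mixed stretch are studied in [8, 19].

The proof of Theorem 2 uses the two-level sampling of Woodruff [22] and the heavy path decomposition of Sleator and Tarjan [20]. Heavy paths were applied to a single vertex failure by Baswana and Khanna [4] and Parter [16].

The hierarchy behind Theorems 3 and 4 is in the spirit of the high-degree hierarchies of Duan and Pettie [10] and Duan, Gu and Ren [9], and of hop-constrained expander decompositions [14]. We bound its size by showing that an auxiliary graph built from a sequence of cuts is sparse, an idea that we take from Haeupler, Hershkowitz and Tan [13]. For recent work on multiplicatively approximate oracles and labels under vertex failures, see Long [15].

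### Outline of the paper

Section 2 fixes notation, and Section 3 explains the main ideas. Section 4 proves Theorem 2. Section 5, which can be read independently of it, proves Theorem 3. Section 6 proves Theorem 4 and lists its consequences. Section 7 gives the lower bound, and Section 8 concludes.

## 2 Preliminaries

Graphs are undirected and unweighted, $n\ge2$, and logarithms are to base $2$. We use the following notation.

- $d_X(u,v)$: the distance between $u$ and $v$ in $G\setminus X$, for $X\subseteq V$.
- $|P|$: the number of edges of a path or walk $P$.
- $P[u,v]$: the subpath of $P$ between $u$ and $v$.

A path $Q$ is *replaced with error $\gamma$* if $H\setminus F$ contains a walk between its endpoints of length at most $|Q|+\gamma$.

**Fact 5.**

a. *(Baswana et al. [3]) Every graph has a subgraph with $O(n^{4/3})$ edges and additive stretch $6$, computable in polynomial time.*

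b. *(Bodwin and Patel [7]) For integers $k,f\ge1$, every graph has a subgraph $H$ with $O(f^{1-1/k}n^{1+1/k})$ edges such that $\mathrm{dist}_{H\setminus F}\le(2k-1)\,\mathrm{dist}_{G\setminus F}$ for all sets $F$ of at most $f$ vertices. It is computable in polynomial time for fixed $f$.*

c. *(Greedy hitting set) Given $N\ge2$ subsets of $V$, each of size at least $q$, one can find in polynomial time a set of $O((n/q)\log N)$ vertices meeting all of them.*

We call the subgraph in (b) an *$f$-VFT multiplicative $(2k-1)$-spanner*. It replaces every edge of $G\setminus F$ with error $2k-2$. For $k=\lceil\log n\rceil$ it has $O(fn)$ edges.

## 3 Overview

**Constant stretch.** Without failures, the exponent $4/3$ is obtained by storing one path for each pair $(b,a)$ of sampled vertices. We can afford polylogarithmically many paths per pair. Suppose the path from $b$ to $a$ in a shortest path tree meets a failed vertex $x$. If it leaves $x$ through a light child, then $x$ is one of only $O(\log n)$ candidates, so we can prepare for its failure in advance and repeat the argument in $G\setminus\{x\}$.

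Otherwise the path leaves $x$ through its heavy child. Two targets that get stuck in this way at the same child are joined by a short walk that avoids all failures. Hence $x$ gives no significant shortcut between them. Apart from a window of constant length, the stretch between two such targets can then be handled by a spanner for $f-1$ failures.

**Any number of failures.** Here we prepare only $O(\log n)$ induced subgraphs of $G$, chosen without knowing $f$. They are obtained by deleting the vertices whose failure would move many nearby vertices far apart. We prove that every shortest path of $G\setminus F$ splits into $\tilde O(|F|)$ pieces, each of which is a single edge or lies far from $F$ in one of these subgraphs. On a piece that is far from $F$, an ordinary spanner of the subgraph cannot run into a failure.

## 4 Spanners for a Constant Number of Failures

We proceed by induction on $f$. Let $H_0$ be the spanner of Fact 5a, with $\beta_0=6$. Fix $f\ge1$, and let $H_{f-1}$ be an $(f-1)$-VFT spanner with integer additive stretch $\beta=\beta_{f-1}$. Put $\Delta=n^{1/3}$. We may assume $\Delta\ge2f$, since otherwise $G$ has constant size. A vertex is *dense* if its degree is at least $\Delta$.

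**Centers.** Let $A$ be a set meeting $N(v)\setminus F$ for every dense vertex $v$ and every $F$ with $|F|\le f$, where $N(v)$ is the set of neighbors of $v$. By Fact 5c we can take $|A|=O(n^{2/3}\log n)$. Every dense vertex has at least $f+1$ neighbors in $A$.

**Roots.** For every $F$ with $|F|\le f$ and every pair $s,t$ connected in $G\setminus F$, fix a shortest $s$–$t$ path $P$ in $G\setminus F$. It has *rank* $j$ if its number of dense vertices lies in $[2^j,2^{j+1})$.

A vertex outside $F$ is adjacent to at most three vertices of $P$. So if $P$ has rank $j$, then at least $2^j\Delta/6$ vertices outside $F$ are adjacent to a dense vertex of $P$. Let $B_j$ meet this set for every fixed path of rank $j$. By Fact 5c we can take $|B_j|=O(2^{-j}n^{2/3}\log n)$.

**Definition 6** (Canonical walks). *Let $b\notin X\subseteq V$. A* node *is a pair $(v,\tau)$ such that $G\setminus X$ has a walk of length exactly $\tau$ from $b$ to $v$, and $\tau\le d_X(b,v)+4$. Let $T(b,X)$ be a tree on these nodes, rooted at $(b,0)$, in which the path to each node $(v,\tau)$ traces such a walk with the fewest dense vertices, counted with multiplicity. These walks are called* canonical.

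Every prefix of a walk ending at a node also ends at a node, by the triangle inequality. Thus $T(b,X)$ exists, and it can be computed by dynamic programming over $\tau$. Each vertex occurs in at most five nodes.

For each internal node, call one child with a largest subtree *heavy* and the other children *light*. A path from the root moves to a light child at most $\log(5n)$ times.

**Definition 7** (States). *A vertex $x\notin\{a,b\}$ is* light for $(b,a,X)$ *if the path in $T(b,X)$ to some node $(a,\tau)$ moves from a node of $x$ to a light child. Let $\mathcal S_0(b,a)=\{\emptyset\}$. Let $\mathcal S_{i+1}(b,a)$ consist of $\mathcal S_i(b,a)$ together with all sets $X\cup\{x\}$, where $X\in\mathcal S_i(b,a)$ and $x$ is light for $(b,a,X)$.*

---

**Procedure** VFT-Spanner$(G,f)$: builds $H=H_f$ from $H_{f-1}$.

1. Start with $H_{f-1}$, an $f$-VFT multiplicative $5$-spanner, and all edges having a non-dense endpoint.
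2. For each dense vertex, add $f+1$ edges joining it to $A$.
3. For each $j$, each $b\in B_j$, each $a\in A$ and each $X\in\mathcal S_f(b,a)$, add every canonical walk from $b$ to $a$ in $T(b,X)$ that has at most $2^{j+1}+2$ dense vertices.

---

### 4.1 Space Analysis

Apart from $H_{f-1}$, Steps 1 and 2 add $O(n^{4/3})$ edges. At most $5\log(5n)$ vertices are light for a given triple, so
$$|\mathcal S_f(b,a)|\le(1+5\log(5n))^f .$$
An edge that is missing after Step 1 has two dense endpoints. Hence each walk in Step 3 adds $O(2^j)$ new edges, and Step 3 adds in total
$$\sum_{j\le\log n}O\big(|B_j|\cdot|A|\cdot\log^fn\cdot2^j\big)=O(n^{4/3}\log^{f+3}n)$$
edges. For fixed $f$, every step takes polynomial time.

### 4.2 Properties of canonical walks

Fix $F$ with $|F|\le f$, and let $P$ be the fixed shortest $s$–$t$ path in $G\setminus F$. If $P$ has no dense vertex, then it lies in $H$. Otherwise let $j$ be its rank, and choose $b\in B_j\setminus F$ adjacent to a dense vertex $r$ of $P$.

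For each dense vertex $p$ of $P$, Step 2 provides an edge of $H$ to some $a(p)\in A\setminus F$. Call $p$ *good* if $H\setminus F$ contains a walk from $b$ to $a(p)$ of length $|P[r,p]|+2$.

**Lemma 8.** *The dense vertices of $P$ that are not good can be given labels from a set of size at most $5f2^{f-1}$, so that the following holds. If $p$ and $p'$ have the same label, then some $x\in F$ satisfies*
$$d_{F\setminus\{x\}}(p,x)+d_{F\setminus\{x\}}(x,p')\ \ge\ |P[p,p']|-10. \tag{1}$$

*Proof.* Fix $p$, and put $a=a(p)$ and $L=|P[r,p]|+2$. The *reference walk* goes from $b$ to $r$, along $P$ to $p$, and then to $a$. It avoids $F$, has length $L$, and has at most $2^{j+1}+2$ dense vertices. Since $P$ is shortest in $G\setminus F$, we also have $d_F(b,a)\ge L-4$.

We maintain a set $X\subseteq F$ with $X\in\mathcal S_{|X|}(b,a)$, starting from $X=\emptyset$. If $L\le d_X(b,a)+4$, then $(a,L)$ is a node of $T(b,X)$, and we take it as the *target*. Otherwise the target is $(a,d_X(b,a))$. In the latter case its canonical walk has length less than $L-4$, and therefore meets $F$.

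Suppose the canonical walk to the target avoids $F$. Then the target is $(a,L)$, and the walk has no more dense vertices than the reference walk. It was added in Step 3, so $p$ is good.

Otherwise, let $(x,\tau)$ be the last node with $x\in F$ on the path to the target. Then $x\notin X\cup\{a,b\}$. If the path continues to a light child, replace $X$ by $X\cup\{x\}$ and repeat. If it continues to the heavy child, stop and give $p$ the label $(X,x,\tau)$. The process ends because $X$ grows inside $F$. There are at most $f$ choices for $x$, at most $2^{f-1}$ for $X$, and then at most five for $\tau$.

Now suppose $p$ and $p'$ both have label $(X,x,\tau)$, with final targets $(a,\theta)$ and $(a',\theta')$. Both targets descend from the heavy child of $(x,\tau)$ in $T(b,X)$, and the walks from that child to the two targets avoid $F$. Therefore
$$|P[p,p']|\le d_F(a,a')+2\le(\theta-\tau-1)+(\theta'-\tau-1)+2 .$$
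Moreover,
$$\theta\le d_X(b,a)+4\le\tau+d_X(x,a)+4\le\tau+d_X(x,p)+5,$$
and likewise for $\theta'$. It follows that $|P[p,p']|\le d_X(x,p)+d_X(x,p')+10$. Since $X\subseteq F\setminus\{x\}$, this implies (1). □

Inequality (1) says that restoring $x$ would barely shorten $P[p,p']$. The next lemma shows that one failure fewer is then enough.

**Lemma 9.** *If $p,p'\in P$ and $x\in F$ satisfy (1), then $P[p,p']$ is replaced with error $6\beta+48$.*

*Proof.* Write $P[p,p']=(q_0,\dots,q_L)$. Put $D_u=d_{F\setminus\{x\}}(q_u,x)$, and for $u\le v$ define
$$g(u,v)=D_u+D_v-(v-u).$$
The triangle inequality and (1) give $g(u,v)\ge g(0,L)\ge-10$.

If $g(u,v)>\beta$, then $P[q_u,q_v]$ is replaced with error $\beta$. Indeed, $H_{f-1}$ contains a $q_u$–$q_v$ path that avoids $F\setminus\{x\}$ and has length at most $v-u+\beta$. This path is shorter than $D_u+D_v$, so it avoids $x$ too.

We may therefore assume $g(0,L)\le\beta$, and in particular all $D_u$ are finite. Let $u$ be the smallest index with $g(0,u)\le\beta$, and put $v=u+\beta+11$. If $u\ge1$, then $P[q_0,q_{u-1}]$ is replaced with error $\beta$. If $v\le L$, then
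$$g(v,L)=g(0,L)+g(u,v)+2(v-u)-g(0,u)\ge-20+2(\beta+11)-\beta>\beta,$$
so $P[q_v,q_L]$ is also replaced with error $\beta$.

At most $\beta+12$ edges remain. The multiplicative $5$-spanner replaces each of them with error $4$. The total error is at most $2\beta+4(\beta+12)$. □

### 4.3 Stretch Analysis

We build a walk from $s$ to $b$ in $H\setminus F$ by moving along $P$ from $s$ toward $r$. At the current vertex $p$, apply the first applicable rule.

1. If $p=r$, reach $b$ in at most five steps through the multiplicative spanner, and stop.
2. If $p$ is not dense, cross the next edge of $P$, which belongs to $H$.
3. If $p$ is good, move to $a(p)$ and then to $b$, and stop. This takes $|P[p,r]|+3$ steps.
4. Otherwise, let $p'$ be the last vertex of $P[p,r]$ with the same label as $p$. Move to $p'$ with error $6\beta+48$, by Lemmas 8 and 9. If $p'\ne r$, cross the next edge with error $4$.

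Rule 4 is applied at most once per label. The walk thus has length at most
$$|P[s,r]|+5f2^{f-1}(6\beta+52)+5 .$$
The same argument gives a walk from $t$ to $b$. Joining the two walks shows that $H$ is an $f$-VFT spanner with additive stretch
$$\beta_f=5f2^{f}(6\beta_{f-1}+52)+10=2^{O(f^2)} .$$
Together with Section 4.1, this proves Theorem 2.

## 5 Extension to Any Number of Failures

Throughout this section let
$$m=\lceil\log n\rceil,\qquad K=4m,\qquad\lambda=5(m+1).$$

**Definition 10** (Scattered sets). *Let $G'$ be an induced subgraph of $G$, and let $F\subseteq V(G')$. Sets $T_0,\dots,T_m\subseteq V(G')\setminus F$ are* scattered by $F$ in $G'$ *if, for every $j$,*

a. *each vertex of $T_j$ is within distance $2^j$ of $F$ in $G'$, and*

b. *any two distinct vertices of $T_j$ are at distance more than $K2^j$ in $G'\setminus F$.*

### 5.1 A hierarchy of induced subgraphs

**Lemma 11.** *For every $U\subseteq V$ there is $U'\subseteq V$ with $|U'|\le|U|/2$ and the following property. If $T_0,\dots,T_m\subseteq U$ are scattered by a set $F$ in $G\setminus U'$, then $\sum_j|T_j|\le\lambda|F|$.*

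*Proof.* Start with $U'=\emptyset$. While some $F$ and $T_0,\dots,T_m$ violate the property, add $F$ to $U'$. We call this a *round*. A violating set $F$ is nonempty and disjoint from the current $U'$, so the process ends. It remains to bound $|U'|$.

For each $j$ we build an auxiliary multigraph $\Gamma_j$ on $U$. In each round, assign every vertex of $T_j$ to a vertex of $F$ within distance $2^j$. Join the vertices assigned to each $x\in F$ by a path in $\Gamma_j$. The round adds a forest on $T_j$ with at least $|T_j|-|F|$ edges. The endpoints of each new edge are at distance at most $2^{j+1}$ in the graph $G\setminus U'$ at the start of the round.

We claim that $\Gamma_j$ has no cycle of length at most $2m$, including length two. Suppose it has one. Consider the earliest round contributing an edge to this cycle, and let $G^*$ be the graph $G\setminus U'$ at the end of that round.

The edges added in that round form a forest, so the cycle also contains later edges. Take a maximal run of consecutive later edges. Its two ends are distinct vertices of that round's set $T_j$. Each later edge corresponds to a path of length at most $2^{j+1}$ in a subgraph of $G^*$. The two ends are therefore within distance $2m\cdot2^{j+1}=K2^j$ in $G^*$. This contradicts Definition 10b and proves the claim.

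It follows that $\Gamma_j$ has at most $2|U|$ edges. Otherwise it would have a subgraph of minimum degree at least three, in which a ball of radius $m$ would contain at least $3\cdot2^{m-1}>n$ vertices.

Summing over all rounds and all $j$ gives
$$(\lambda-(m+1))\,|U'|\le2(m+1)\,|U| .$$
Hence $|U'|\le|U|/2$. □

Put $U_0=V$. Obtain $U_{i+1}$ by applying Lemma 11 to $U_i$, always in the full graph $G$. Let $h\le\log n$ be the last index with $U_h\ne\emptyset$, and define
$$G_i=G\setminus U_{i+1}\qquad(0\le i\le h).$$
These graphs depend only on $G$. The sets $U_i$ need not be nested.

### 5.2 Properties of replacement paths

The *level* of a path $Q$ is the largest $i$ such that $Q$ contains a vertex of $U_i$. A path of level $i$ lies in $G_i$. For $F\subseteq V$, write $F_i=F\cap V(G_i)$.

**Definition 12** (Safe paths). *Let $c$ be a positive integer. A path $Q$ of level $i$ in $G\setminus F$ is* $c$-safe *if the distance in $G_i$ from $V(Q)$ to $F_i$ is greater than $c|Q|$.*

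If $Q$ is $c$-safe and has level $i$, then every walk in $G_i$ between its endpoints of length at most $c|Q|$ avoids $F$.

**Theorem 13.** *For every nonempty $F\subseteq V$ and every positive integer $c$, each shortest path $P$ of $G\setminus F$ is a concatenation of $O(c|F|\log^3n)$ pieces, each of which is a single edge or is $c$-safe.*

*Proof.* Repeatedly cut off the shortest prefix $R$ of the remaining path that is not $c$-safe. Stop when there is no such prefix.

A single vertex is safe, so each $R$ has at least one edge. Deleting the last edge of $R$ leaves a safe path, and the final remainder is safe as well. If $N$ prefixes are cut off, then we obtain at most $2N+1$ pieces. We now bound $N$.

Suppose $R$ has level $i$, and choose $z(R)\in V(R)\cap U_i$. Since $R$ is not safe, the distance in $G_i$ from $z(R)$ to $F_i$ is at most $(c+1)|R|$. Being finite, it is also at most $2^m$. Define the *scale* of $R$ as
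$$j=\min\{m,\ \lceil\log((c+1)|R|)\rceil\}.$$
Then $z(R)$ is within distance $2^j$ of $F_i$ in $G_i$, and
$$|R|>\frac{2^{j-1}}{c+1}. \tag{2}$$

Fix a level $i$, and put $w=2K(c+1)+1$. For each $j$, list the $N_{ij}$ prefixes of level $i$ and scale $j$ in their order along $P$. Select the first, and every $w$-th one after it. Let $T_j$ be the set of vertices $z(R)$ of the selected prefixes.

Between two selected prefixes lie at least $2K(c+1)$ other prefixes from the same list. These are edge-disjoint, so by (2) their total length exceeds $K2^j$. As $P$ is shortest in $G\setminus F$, the selected vertices are pairwise at distance more than $K2^j$ in $G\setminus F$. The same holds in its subgraph $G_i\setminus F_i$.

Thus $T_0,\dots,T_m\subseteq U_i$ are scattered by $F_i$ in $G_i$, and $|T_j|\ge N_{ij}/w$. Lemma 11 gives $\sum_jN_{ij}\le w\lambda|F|$. Summing over the levels,
$$N\le(h+1)\,w\lambda|F|=O(c|F|\log^3n).\qquad\square$$

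### 5.3 Space and Stretch Analysis

Let $H$ be the union of an $f$-VFT multiplicative $(2k-1)$-spanner of $G$ and, for each $i$, a spanner of $G_i$ with additive stretch $6$. By Fact 5, it has
$$O\big(n^{4/3}\log n+f^{1-1/k}n^{1+1/k}\big)$$
edges.

Let $P$ be a shortest path in $G\setminus F$, where $|F|\le f$. If $F$ is empty, we use the spanner of $G_h=G$. Otherwise apply Theorem 13 with $c=7$, discarding pieces without edges.

For a safe piece $Q$ of level $i$, the spanner of $G_i$ contains a path between its endpoints of length at most $|Q|+6\le7|Q|$. This path avoids $F$, so $Q$ is replaced with error $6$. Each remaining piece is an edge, and is replaced with error $2k-2$.

For $k\ge2$ the total error is $O(kf\log^3n)$. Taking $k=\lceil\log n\rceil$ and $k=3$ proves the two statements of Theorem 3.

## 6 Extending the Analysis to Other Stretch Functions

*Proof of Theorem 4.* Put $k=\lceil\log n\rceil$. For each $G_i$, add to $H$ the assumed subgraph with at most $S$ edges, and a multiplicative $(2k-1)$-spanner with $O(n)$ edges. Also add an $f$-VFT multiplicative $(2k-1)$-spanner of $G$. The total size is $O((S+n)\log n+fn)$.

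Apply Theorem 13 with $c=2k$ to a shortest $s$–$t$ path in $G\setminus F$. This gives at most $M=O(f\log^4n)$ pieces. If $F$ is empty, the whole path is a single safe piece.

For a safe piece $Q$ of level $i$, the two subgraphs chosen for $G_i$ supply a path between its endpoints of length at most
$$\min\{|Q|+e(|Q|),\ 2k|Q|\}.$$
This path avoids $F$, so $Q$ is replaced with error $e(|Q|)$. The lengths of the pieces sum to $d$. Since $e$ is nonnegative, nondecreasing and concave, these errors sum to at most $M\,e(d/M)$. The single edges contribute a further $O(M\log n)$. □

We apply the theorem to three known constructions. Fix constants $\varepsilon,\delta>0$ and an integer $k\ge2$.

- Elkin and Peleg [11] give $e(d)=\varepsilon d+O(1)$ with $S=O(n^{1+\delta})$.
- Tan and Zhang [21] give $e(d)=O(d^{1-1/k})$ with $S=O(n^{1+1/(2^{k+1}-1)+\delta})$.
- Tan and Zhang [21] also give $e(d)=O(n^{0.403})$ with $S=O(n)$.

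In the first two cases, the logarithmic factor in the size can be absorbed into $n^\delta$.

**Corollary 14.** *For every $f\ge1$, every $n$-vertex graph has subgraphs with the following guarantees for each distance $d$ in $G\setminus F$, where $|F|\le f$.*

a. *Distance at most $(1+\varepsilon)d+\tilde O(f)$, with $O(n^{1+\delta}+fn)$ edges.*

b. *Distance at most $d+\tilde O(f^{1/k}d^{1-1/k}+f)$, with $O(n^{1+1/(2^{k+1}-1)+\delta}+fn)$ edges.*

c. *Distance at most $d+\tilde O(fn^{0.403})$, with $O(n\log n+fn)$ edges.*

## 7 Lower Bound on the Stretch

The stretch in Theorem 3 must grow almost linearly with $f$. The following argument adapts the chained construction of Bodwin et al. [6], using binary trees to select edges.

**Proposition 15.** *Let $\beta\ge0$ be an integer, and suppose $n\ge2\beta+4$ and $f\ge(\beta+2)\log n$. There is an $n$-vertex graph for which every $f$-VFT spanner with additive stretch $\beta$ has $\Omega(n^2/(\beta+2)^2)$ edges.*

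*Proof.* Put $k=\lfloor\beta/2\rfloor+1$, and let $q$ be the largest power of two not exceeding $n/(4k)$. A *gadget* consists of two complete binary trees with $q$ leaves each, together with all $q^2$ edges between their two sets of leaves. Chain $k$ gadgets by identifying the second root of each with the first root of the next. Let $s$ and $t$ be the two ends of the chain, and add isolated vertices to reach $n$.

Suppose a subgraph $H$ has fewer than $q^2$ edges. Then it misses an edge $x_iy_i$ between leaves in every gadget $i$. In each gadget, fail the siblings of all non-root vertices on the tree paths to $x_i$ and $y_i$. This uses $2k\log q\le f$ failures.

Every surviving $s$–$t$ path passes through $x_i$ and $y_i$ for each $i$. These vertices are adjacent in $G\setminus F$. They have no common neighbor, so in $H\setminus F$ their distance is at least three. The additive error is therefore at least $2k>\beta$. Hence a spanner with stretch $\beta$ needs at least $q^2=\Omega(n^2/(\beta+2)^2)$ edges. □

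## 8 Conclusion

For every fixed number of vertex failures, the optimal size exponent at constant additive stretch is $4/3$, as it is without failures. With stretch $\tilde O(f)$, size $\tilde O(n^{4/3})$ remains possible for up to $n^{1/3}$ failures.

Two questions remain open. First, can the stretch $2^{O(f^2)}$ in Theorem 2 be reduced to $O(f)$, as for edge failures? Second, can the spanners of Theorem 3 be computed in time polynomial in both $n$ and $f$? An efficient version of Lemma 11 would be the main step toward the latter.

## References

[1] A. Abboud and G. Bodwin. The 4/3 additive spanner exponent is tight. *J. ACM*, 2017.

[2] Y. Afek, A. Bremler-Barr, H. Kaplan, E. Cohen and M. Merritt. Restoration by path concatenation: fast recovery of MPLS paths. *Distributed Computing*, 2002.

[3] S. Baswana, T. Kavitha, K. Mehlhorn and S. Pettie. Additive spanners and $(\alpha,\beta)$-spanners. *ACM Trans. Algorithms*, 2010.

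[4] S. Baswana and N. Khanna. Approximate shortest paths avoiding a failed vertex: near optimal data structures for undirected unweighted graphs. *Algorithmica*, 2013.

[5] D. Bilò, F. Grandoni, L. Gualà, S. Leucci and G. Proietti. Improved purely additive fault-tolerant spanners. *ESA*, 2015.

[6] G. Bodwin, F. Grandoni, M. Parter and V. Vassilevska Williams. Preserving distances in very faulty graphs. *ICALP*, 2017.

[7] G. Bodwin and S. Patel. A trivial yet optimal solution to vertex fault tolerant spanners. *PODC*, 2019.

[8] G. Braunschvig, S. Chechik, D. Peleg and A. Sealfon. Fault tolerant additive and $(\mu,\alpha)$-spanners. *Theoretical Computer Science*, 2015.

[9] R. Duan, Y. Gu and H. Ren. Approximate distance oracles subject to multiple vertex failures. *SODA*, 2021.

[10] R. Duan and S. Pettie. Connectivity oracles for graphs subject to vertex failures. *SIAM J. Computing*, 2020.

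[11] M. Elkin and D. Peleg. $(1+\varepsilon,\beta)$-spanner constructions for general graphs. *SIAM J. Computing*, 2004.

[12] M. Gupta and S. Khan. Multiple source dual fault tolerant BFS trees. *ICALP*, 2017. arXiv:1704.06907.

[13] B. Haeupler, D. E. Hershkowitz and Z. Tan. Parallel greedy spanners. Preprint, 2023.

[14] B. Haeupler, H. Räcke and M. Ghaffari. Hop-constrained expander decompositions, oblivious routing, and distributed universal optimality. *STOC*, 2022.

[15] Y. Long. Vertex-failure distance oracles and labeling schemes: compact and constant-approximate. arXiv:2610.02016, 2026.

[16] M. Parter. Vertex fault tolerant additive spanners. *DISC*, 2014.

[17] M. Parter. Dual failure resilient BFS structure. *PODC*, 2015.

[18] M. Parter and D. Peleg. Sparse fault-tolerant BFS trees. *ESA*, 2013.

[19] M. Parter, E. Popova and E. Tzalik. New fault-tolerant $(\alpha,\beta)$-spanners. arXiv:2610.33934, 2026.

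[20] D. D. Sleator and R. E. Tarjan. A data structure for dynamic trees. *J. Computer and System Sciences*, 1983.

[21] Z. Tan and T. Zhang. Almost-optimal sublinear additive spanners. *STOC*, 2023.

[22] D. P. Woodruff. Additive spanners in nearly quadratic time. *ICALP*, 2010.
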